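\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,euscript}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cl}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{df}{Definition}

\newcommand{\so}{\mathfrak{so}}
\newcommand{\gS}{\EuScript S}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\ka}{\kappa}
\newcommand{\ap}{\alpha}
\newcommand{\lb}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\esi}{\varepsilon}
\newcommand{\sfb}{\mathsf b}
\newcommand{\PC}{{\sf PC}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\lg}{\langle}
\newcommand{\rg}{\rangle}

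\begin{document}
\setlength{\parskip}{3pt plus 2pt minus 0pt}

\title[Integrable Poincar\'e--Zhukovsky systems]
{Poisson-commutative subalgebras of $\gS(\so_4)$ and the classification of integrable
Poincar\'e--Zhukovsky systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Compatible Poisson brackets supply Poisson-commutative subalgebras of maximal transcendence degree.
We study the converse problem for $\so_4$ and the nine-parameter family of Poincar\'e--Zhukovsky
Hamiltonians. We prove that a non-degenerate Hamiltonian of this family has an additional rational first
integral if and only if it belongs to the Schottky--Manakov, Steklov, or Adler--van Moerbeke case.
No bound on the degree of the integral and no form of the Painlev\'e property is assumed. The proof shows
that {\bf (1)} an additional integral forces the existence of a curve of invariant three-dimensional
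subspaces and {\bf (2)} such a curve leads to one of the three classical families.
\end{abstract}
\maketitle

\section{Introduction}

Panyushev and Yakimova~\cite{py} attach a pencil of compatible Poisson brackets and a
Poisson-commutative (=\,\PC) subalgebra of $\gS(\mathfrak q)$ to any near-derivation of a Lie algebra
$\mathfrak q$. This extends a construction of Vinberg~\cite{vi95}. Pencils are the main source of \PC\
subalgebras of maximal transcendence degree, that is, of integrable systems on $\mathfrak q^*$. They do
not tell us, however, whether any integrable systems have been missed. In this article, we answer this
question for the best known family of quadratic Hamiltonians on $\so_4$.

Let $S=(S_1,S_2,S_3)$ and $T=(T_1,T_2,T_3)$ be the standard bases of the two simple ideals of
$\so_4=\so_3\dotplus\so_3$. The Poisson centre of $\gS(\so_4)$ is generated by the Casimir elements
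$S^2=\sum S_i^2$ and $T^2=\sum T_i^2$, and a \PC\ subalgebra has transcendence degree at most $4$.
The {\it Poincar\'e--Zhukovsky Hamiltonian} is
\begin{equation}\label{eq:H}
   H=\tfrac12\textstyle\sum_{i=1}^3\,(a_iS_i^2+2b_iS_iT_i+c_iT_i^2),\qquad a_i,b_i,c_i\in\BC .
\end{equation}
If $a,b,c$ are regarded as diagonal matrices, then the equations of motion are
\begin{equation}\label{eq:PZ}
   \dot S=S\times(aS+bT),\qquad \dot T=T\times(bS+cT).
\end{equation}
They describe a rigid body with an ellipsoidal cavity filled with an ideal fluid, and also the geodesics of a
left-invariant metric on $SO_4$. We say that $H$ is

\textbullet\ \ {\it non-degenerate}, if the $a_i$ are pairwise distinct, the $c_i$ are pairwise distinct, and
$b_1b_2b_3\ne0$;

\textbullet\ \ {\it integrable}, if \eqref{eq:PZ} has a rational first integral that is algebraically independent
of $S^2$, $T^2$, and $H$.

\noindent
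Both properties are preserved if one adds a combination of $S^2$ and $T^2$ to $H$, multiplies $H$ by a
nonzero number, interchanges $S$ and $T$, or changes the signs of two of the $T_i$. Hamiltonians related by
these operations are said to be {\it equivalent}. Below, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$.

\begin{thm}\label{thm:main}
For a non-degenerate Hamiltonian~\eqref{eq:H}, the following conditions are equivalent:
\begin{itemize}
\item[\sf (1)] $H$ lies in a \PC\ subalgebra of\/ $\gS(\so_4)$ of transcendence degree $4$;
\item[\sf (2)] $H$ is integrable;
\item[\sf (3)] $H$ is equivalent to a member of one of the following families:
\end{itemize}
\begin{align*}
{\sf (M)}\quad & a=c,\qquad \textstyle\sum_i\,(b_i^2-a_i^2)(a_k-a_j)=0;\\
{\sf (S)}\quad & a_i=-u\ka_i^2,\quad b_i=u\ka_i^{-1}+v\ka_i,\quad c_i=-v\ka_i^{-2},
   \qquad \ka_1\ka_2\ka_3=1;\\
{\sf (A)}\quad & a_i=\frac{2u_i-b_i}{3},\quad b_i=\frac{(u_i-u_j)(u_i-u_k)}{3u_i},\quad
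   c_i=-\frac{u_ju_k}{u_i},\qquad u_1+u_2+u_3=0 .
\end{align*}
\end{thm}

These are the cases of Schottky--Manakov, Steklov, and Adler--van Moerbeke. Their integrability is known,
and each of them is related to compatible brackets, see Section~\ref{sect:three}. The new assertion is that
there are no further cases.

Let us recall what was known. Adler and van Moerbeke found that the three families exhaust the
{\it algebraically\/} completely integrable non-degenerate systems~\eqref{eq:PZ}, see~\cite{avm84,avm87}.
This notion requires the complex invariant surfaces to be open parts of abelian surfaces, with a linear flow.
It is much more restrictive than the existence of an integral. Veselov~\cite{ves} obtained two arithmetic
conditions necessary for Liouville integrability, one for each simple ideal; see also~\cite{faye}. They leave
infinitely many families of candidates. Further necessary conditions for $a=c$ appear in~\cite{lyz}. Sokolov
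and Wolf~\cite{sw} suggested that the three cases are the only integrable ones among the diagonal
Hamiltonians. Theorem~\ref{thm:main} confirms this for all non-degenerate $H$. Degenerate Hamiltonians,
which include the familiar systems with a linear integral or with $b=0$, are not treated here.

The proof is based on the invariant subspaces of~\eqref{eq:PZ} of the form $\{T_i=\ka_iS_i,\ i=1,2,3\}$. They
are parametrised by a subscheme $Z\subset(\BP^1)^3$, which consists of six points for a generic $H$.

\textbullet\ \ Each isolated point of $Z$ has an {\it index}. If $Z$ is finite, then the indices add up to $1$.

\textbullet\ \ If $H$ is integrable and $Z$ is finite, then every index is a non-positive real number. For
simple points, this follows from the monodromy of a Fuchsian system of rank three. Multiple points need
separate arguments, and they take up most of the article.

\textbullet\ \ Hence $Z$ contains a curve. The possible curves can be listed by elementary means.

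Several ingredients come from earlier work. A curve of leading terms of Laurent solutions is the starting point
of~\cite{avm84,avm87}, where its existence is a consequence of algebraic integrability. The use of monodromy
is due to Ziglin~\cite{zig}, and variational equations along elliptic solutions of Euler equations occur
in~\cite{ves,haine}. Global relations between local exponents have been exploited by Guillot~\cite{gui} and by
Maciejewski and Przybylska~\cite{mp}.

The article is organised in the following way. The scheme $Z$ and the index are introduced in
Section~\ref{sect:euler}. Section~\ref{sect:ell} deals with the points of $Z$ that carry elliptic solutions. In
Section~\ref{sect:limit}, we obtain obstructions to integrability for two special types of Hamiltonians. In
Section~\ref{sect:deg}, we handle the remaining points and conclude that $Z$ is infinite. The curves in $Z$ are
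described in Section~\ref{sect:curves}, and the proof is completed in Section~\ref{sect:three}.

{\it\bfseries Notation.} The ground field is $\BC$. We set $d_i=a_k-a_j$ and $d'_i=c_k-c_j$. Except in
Section~\ref{sect:limit}, $H$ is a non-degenerate Hamiltonian~\eqref{eq:H}.

\section{Graded quadratic vector fields and Euler subspaces}\label{sect:euler}

\noindent
Let $V=V_1\oplus V_2\oplus V_3$ with $\dim V_i=2$. A {\it graded quadratic field\/} on $V$ is a vector field $X$ of
the form $\dot v_i=B_i(v_j,v_k)$, where the maps $B_i\colon V_j\times V_k\to V_i$ are bilinear. Such a field has zero
divergence. A polynomial on $V$ is said to be {\it even}, if it is invariant under each of the three
substitutions $v_i\mapsto -v_i$. System~\eqref{eq:PZ} is graded quadratic, with $v_i=(S_i,T_i)$:
\[
  \dot S_i=d_iS_jS_k+b_kS_jT_k-b_jS_kT_j,\qquad \dot T_i=d'_iT_jT_k+b_kT_jS_k-b_jT_kS_j .
\]

\subsection{First integrals}
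For $a=c$, the passage from rational to polynomial integrals is due to Popov and Strelcyn~\cite{ps}.

\begin{lm}\label{lm:poly}
If $H$ is integrable, then \eqref{eq:PZ} has an even homogeneous polynomial first integral $F$ that is
algebraically independent of $S^2,T^2,H$.
\end{lm}
\begin{proof}
Let $g/h$ be a first integral with $g,h$ coprime. Then $Xg=\lb g$ and $Xh=\lb h$, where $\lb$ is a linear form,
since $X$ raises degrees by one. Each substitution $v_i\mapsto-v_i$ takes $X$ to $-X$. The products of two such
substitutions generate a group $K$ that preserves $X$ and fixes no nonzero linear form. Hence all coefficients of
the polynomial $\prod_{\sigma\in K}\sigma(g-th)$ in $t$ are first integrals, and $g/h$ is algebraic over them.
Thus the algebra of polynomial first integrals has transcendence degree at least $4$. It is graded and integral
over its even part.
\end{proof}

In particular, conditions {\sf (1)} and {\sf (2)} of Theorem~\ref{thm:main} are equivalent. We shall often take
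initial forms with respect to a divisorial valuation. This will be the order of vanishing along a subspace or a
divisor, or the order with respect to integral weights of the variables.

\begin{lm}[Ziglin~\cite{zig}]\label{lm:zig}
Suppose that $F_1,\dots,F_n$ are algebraically independent and so are the initial forms of
$F_1,\dots,F_{n-1}$. Then the initial form of some polynomial in $F_1,\dots,F_n$ is algebraically independent of
these $n-1$ initial forms.
\end{lm}

Indeed, the restriction of the valuation to $\BC(F_1,\dots,F_n)$ is trivial or divisorial, so its graded algebra
has transcendence degree $n$. In our applications to homogeneous polynomials, the new polynomial can be
replaced with one of its homogeneous components.

\subsection{Euler subspaces}
Let $Z=Z(X)\subset\prod_i\BP(V_i)$ be the zero scheme of the three trilinear forms
$v_i\wedge B_i(v_j,v_k)$. Choose linear coordinates in each $V_i$, and write $v_i=(1,\ka_i)$ and
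$B_i(v_j,v_k)=(\mu_i,\mu'_i)$. In this chart, $Z$ is given by
\[
    f_i:=\ka_i\mu_i-\mu_i'=0,\qquad i=1,2,3 .
\]
Let $J=(\partial f_i/\partial\ka_l)$ be the Jacobi matrix. Its diagonal entries are $\mu_1,\mu_2,\mu_3$.

For $p\in Z$, the {\it Euler subspace} $W_p=\{\sum s_iv_i\}$ is invariant, and the restriction of $X$ to it is
$\dot s_i=\mu_i(p)s_js_k$. We say that $p$ is {\it elliptic}, {\it trigonometric}, or {\it stationary}, if the
number of zeros among the $\mu_i(p)$ is $0$, $1$, or $3$, respectively.

For~\eqref{eq:PZ}, every point is of one of these types. Indeed, if $v_i=(\sigma_i,\sigma'_i)$, then the
conservation of $S^2$ and $T^2$ on $W_p$ means that
\begin{equation}\label{eq:cas}
   \textstyle\sum\mu_i\sigma_i^2=\sum\mu_i\sigma_i'^{\,2}=0 ,
\end{equation}
so it is impossible that exactly two $\mu_i$ vanish. In the chart $\ka_i=T_i/S_i$, we have
\begin{equation}\label{eq:f}
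  \mu_i=d_i+b_k\ka_k-b_j\ka_j,\qquad f_i=\ka_i\mu_i-(b_k\ka_j-b_j\ka_k+d'_i\ka_j\ka_k).
\end{equation}
Here $\sum\mu_i=0$ and $\sum\mu_i\ka_i^2=\sum\ka_if_i$. In vector form,
\begin{equation}\label{eq:PP}
  f=P\ka-P'\ka^\vee,\qquad \ka^\vee=\begin{pmatrix}\ka_2\ka_3\\ \ka_3\ka_1\\ \ka_1\ka_2\end{pmatrix},\qquad
  P=\begin{pmatrix} d_1&-b_3&b_2\\ b_3&d_2&-b_1\\ -b_2&b_1&d_3\end{pmatrix},
\end{equation}
and $P'$ is obtained from $P$ by replacing $d_i$ with $d_i'$. Both matrices have rank at least $2$, because
$P_{12}P_{23}P_{31}\ne P_{21}P_{32}P_{13}$. Also,
\begin{equation}\label{eq:det}
   \det P=d_1d_2d_3+\textstyle\sum b_i^2d_i=\sum\,(b_i^2-a_i^2)d_i .
\end{equation}
The subspaces $\{T=0\}$ and $\{S=0\}$ give two elliptic points of $Z$, denoted by $0$ and $\infty$. The Jacobi
matrices at these points are $P$ and $P'$.

\subsection{The index}
\begin{df}
The {\it index\/} of an isolated point $p\in Z$ is the Grothendieck residue
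\[
    \iota(p)=\operatorname{Res}_p\frac{\mu_1\mu_2\mu_3\,d\ka_1\wedge d\ka_2\wedge d\ka_3}{f_1f_2f_3}.
\]
\end{df}
A change of coordinates in $V_i$ alters $\mu_i\,d\ka_i/f_i=d\ka_i/(\ka_i-\mu'_i/\mu_i)$ by a holomorphic form.
Hence $\iota(p)$ does not depend on the chart. If $p$ is a simple point, then
$\iota(p)=\mu_1\mu_2\mu_3/\det J$. The following is a version of the holomorphic Lefschetz formula.

\begin{prop}\label{prop:sum}
If $Z$ is finite, then it has length $6$ and $\sum_{p\in Z}\iota(p)=1$.
\end{prop}
\begin{proof}
The length is the intersection number of three divisors of type $(1,1,1)$. The sum of the residues is continuous
under perturbations of the $B_i$, so we may assume that the $B_i$ are generic. Apply the global residue
theorem~\cite[Ch.\,5, \S1]{gh} to the divisors $\{f_i=0\}\cup\{\ka_i=\infty\}$, $i=1,2,3$. The form
$\mu_i\,d\ka_i/f_i$ has residue $-1$ along $\ka_i=\infty$. The intersection points with only $\ka_1$ infinite
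correspond to the two fixed points of a M\"obius transformation. If $\lb^{\pm1}$ are its multipliers, then these
points contribute $-(1-\lb)^{-1}-(1-\lb^{-1})^{-1}=-1$. Each of the three points with two infinite coordinates
contributes $1$, and the point with three infinite coordinates contributes $-1$. Thus
$\sum\iota(p)-3+3-1=0$.
\end{proof}

\section{Elliptic points}\label{sect:ell}

\noindent
Let $p$ be an elliptic point of a graded quadratic field and $W=W_p$. Choose coordinates $(s_i,y_i)$ in $V_i$
such that $W=\{y=0\}$ and $\mu_i(p)=1$. Linearising in $y$, we obtain
\begin{equation}\label{eq:nve}
    \dot s_i=s_js_k,\qquad \dot y_i=M_{ij}s_ky_j+M_{ik}s_jy_k ,
\end{equation}
where $M$ is a constant matrix with zero diagonal and $J=I-M$. The trajectories in $W$ are given by
$s_i^2=w-e_i$, where the constants $e_1,e_2,e_3$ will always be generic. In the variables $z_i=s_iy_i$,
system~\eqref{eq:nve} becomes the Fuchsian system
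\begin{equation}\label{eq:fuchs}
    \frac{dz}{dw}=\sum_{i=1}^3\frac{A_i}{w-e_i}\,z,\qquad A_i=\tfrac12\,CE_{ii},\qquad C=I+M .
\end{equation}
Here $E_{ii}$ is a matrix unit. The residues $A_i$ do not depend on $e$ and have eigenvalues $0,0,\frac12$.
Hence the monodromy around $e_i$ is a reflection, all solutions are bounded near $e_i$, and a solution holomorphic
at $e_i$ satisfies $z_i(e_i)=0$. The exponents of growth at infinity are the eigenvalues of $C/2$. Note that
$\tr C=3$ and that $\iota(p)=1/\det(2I-C)$ if $p$ is simple.

Let $G$ be the Zariski closure of the monodromy group of~\eqref{eq:fuchs}. The initial form along $W$ of an even
first integral is an even first integral of~\eqref{eq:nve}. It is a polynomial in $z$ with coefficients rational in
$w$. Therefore it defines a $G$-invariant polynomial on the space of solutions.

\begin{lm}\label{lm:bounded}
A nonzero solution of~\eqref{eq:fuchs} that is bounded at infinity cannot span a $G$-stable line.
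\end{lm}
\begin{proof}
The group $G$ would act on this line by $\pm1$. Then the $z_i^2$ are bounded entire functions, so $z$ is constant.
Since $z_i(e_i)=0$, we get $z=0$.
\end{proof}

Suppose that the field has three linearly independent even quadratic integrals $Q_1,Q_2,Q_3$. Their restrictions
to $W$ lie in the two-dimensional space spanned by the $s_i^2-s_j^2$. So we may assume that $Q_3|_W=0$. Consider
the condition
\begin{equation}\tag{$*$}
  \text{no nonzero linear combination of $Q_1,Q_2,Q_3$ vanishes to second order along $W$.}
\end{equation}
If $(*)$ holds, then the initial form of $Q_3$ is $\ell z=\sum\ell_iz_i$ with $\ell\ne0$, and $\ell C=0$.
Moreover, either $Q_1|_W$ and $Q_2|_W$ are independent, or $C$ has two independent left null vectors and hence has
eigenvalues $0,0,3$.

For~\eqref{eq:PZ} and the integrals $S^2,T^2,H$, condition $(*)$ holds at each elliptic point $p\ne0,\infty$.
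Indeed, suppose that the gradient of $\ap S^2+\beta T^2+\gamma H$ vanishes on $W$. If $\gamma\ne0$, then $p$ is
stationary. If $\gamma=0$, then $S$ or $T$ vanishes on $W$.

\begin{prop}\label{prop:integer}
If $H$ is integrable and $p\ne0,\infty$ is elliptic, then the eigenvalues of $C$ are $0,n,3-n$ with $n\in\BZ$.
\end{prop}
\begin{proof}
The eigenvalues of $C$ on $U=\{\ell z=0\}$ are $n$ and $3-n$ for some $n\in\BC$. Suppose that $n\notin\BZ$. The
monodromy at infinity has no eigenvalue $\pm1$ on $U$. Since $G$ acts on any stable line by $\pm1$, it acts
irreducibly on $U$.

Consider the action of $G$ on the affine plane $\{\ell z=1\}$. A fixed point would be a polynomial solution. Its
degree is an integral eigenvalue of $C/2$, hence zero, and this contradicts Lemma~\ref{lm:bounded}. Thus $G$ is
not reductive, and it therefore contains a nonzero translation. By irreducibility, it contains all translations.
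Hence every $G$-invariant polynomial is a function of $\ell z$. This contradicts Lemma~\ref{lm:zig}, applied to
$Q_1,Q_2,Q_3,F$.
\end{proof}

At $p=0$, we have $S_i=\gamma_is_i$ with $\gamma_i\ne0$, and we take $y=T$. Then $M$ is skew-symmetric and
$M_{ij}=b_k\gamma_k\ne0$. Denote its eigenvalues by $0,\pm\nu$. The next assertion is a weak form of Veselov's
condition~\cite{ves}. We include a proof, since we work with complex coefficients.

\begin{prop}\label{prop:ves}
If $H$ is integrable, then $\nu$ is a nonzero integer.
\end{prop}
\begin{proof}
The integral $T^2$ shows that $G\subset O_3$. By Lemma~\ref{lm:zig}, $G$ has two independent invariants. Hence it
contains no Borel subgroup of $SO_3$, and $\dim G\le1$. Let $-h_1,-h_2,-h_3$ be the monodromy reflections. The $h_i$
are involutions in $SO_3$, and $h_1h_2h_3$ has eigenvalues $1,\exp(\pm\pi\sqrt{-1}\,\nu)$.

Suppose that $\nu$ is not a nonzero integer. Then $h_1h_2h_3$ is not an involution. Hence the $h_i$ do not lie in a
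Borel subgroup. Nor do they all lie in the non-identity component of the normaliser of a torus. Thus either they
generate a finite group, or two of them lie in such a component and the third lies in the torus. As $\nu$ is
fixed, these triples form countably many conjugacy classes. So the monodromy is constant, up to conjugation, when
$e$ varies in a small open set.

No two eigenvalues of a residue of~\eqref{eq:fuchs}, including the one at infinity, differ by a nonzero integer.
By Schlesinger's theorem~\cite{iksy}, there is a matrix $N(e)$ such that
\[
   0=\frac{\partial A_l}{\partial e_3}=\Bigl[\frac{A_3}{e_3-e_l}+N,\;A_l\Bigr],\qquad l=1,2 .
\]
Differentiating $\tr(A_1A_2)$, we obtain $\tr(A_3[A_1,A_2])=0$. But this trace equals
$\frac14M_{12}M_{23}M_{31}\ne0$.
\end{proof}

We turn to multiple points. Part {\sf (ii)} below is needed in Section~\ref{sect:deg}.

\begin{prop}\label{prop:multiple}
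Let $X_\delta$ be a graded quadratic field with even homogeneous first integrals $Q_1,Q_2,Q_3,F$, where the $Q_l$
are quadratic. Suppose that all these data are polynomial in $\delta$ and that the four integrals are
algebraically independent for $\delta=0$. Let $p\in Z(X_0)$ be an elliptic point satisfying $(*)$, and let $Jr=0$
with $r\ne0$. Then
\begin{itemize}
\item[\sf (i)] $p$ is not isolated in $Z(X_0)$;
\item[\sf (ii)] if $r_1r_2r_3\ne0$, then $Z(X_\delta)$ is infinite for all small $\delta$.
\end{itemize}
For an integrable system~\eqref{eq:PZ}, assertion {\sf (i)} also holds at $p=0,\infty$ whenever $\det J=0$.
\end{prop}
\begin{proof}
The eigenvalues of $C$, and of $J=2I-C$, are $0,1,2$.

(a) {\it A normal form.} Use the coordinates $\rho=1/s_1$ and
\[
   x=(s_2/s_1-1,\ s_3/s_1-1,\ y_1/s_1,\ y_2/s_1,\ y_3/s_1).
\]
We have $\dot s_1=s_1^2u(x,\delta)$ with $u(0,0)=1$. The trajectories satisfy
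$\rho\,dx/d\rho=Y(x,\delta)$, where the field $Y$ is holomorphic near the origin and $Y(0,0)=0$. The eigenvalues of
its linear part in $x$ are $2,2$ and the eigenvalues of $J$. The zeros of $Y(\cdot,\delta)$ correspond to the
points of $Z(X_\delta)$ near $p$. A homogeneous first integral of degree $d$ has the form $\rho^{-d}g(x,\delta)$
with $Yg=d{\cdot}g$. Write $q_l$ and $f$ for the functions corresponding to $Q_l$ and $F$. Since $X_\delta$ has
zero divergence, the form $u\,dx$ is an eigenvector of $Y$.

Regard $\delta$ as a coordinate with $Y\delta=0$, and let $Y=Y_s+Y_n$ be the formal Jordan
decomposition~\cite[\S4]{iy}. Then $Y_n$ annihilates $q_l$, $f$, and $u\,dx$. By $(*)$, there are formal
coordinates $q_1,q_2,\zeta=q_3,\eta,\xi,\delta$ of $Y_s$-weights $2,2,2,1,0,0$. Multiplying $\eta$ by a unit in
$\BC[[\xi,\delta]]$, we may assume that $u\,dx=dq_1\,dq_2\,d\zeta\,d\eta\,d\xi$. As $Y_n$ preserves the weights and
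the volume,
\[
     Y_n=\vp\,\partial_\xi-\frac{\partial\vp}{\partial\xi}\,\eta\,\partial_\eta,\qquad \vp\in\BC[[\xi,\delta]].
\]
If $\vp=0$, then the zero set of $Y$ is a smooth surface with coordinates $\xi,\delta$, and both assertions hold.
Assume that $\vp\ne0$. Write $\vp=\delta^m(\vp_0(\xi)+O(\delta))$, where $\vp_0$ is nonzero of order $l$. If $p$ is
isolated, then $m=0$ and $l\ge2$.

(b) {\it The invariant foliation.} Set $\delta=0$. The relation $Y_nf=0$ shows that $f$ is a polynomial in
$q_1,q_2,\zeta$, and $\eta\vp_0(\xi)$. By weight considerations, $\xi$ and $\eta$ vanish on $W$. So $\xi,\eta,\zeta$
generate the ideal of $W$. The initial forms of $\xi$, $\rho^{-1}\eta$, $\rho^{-2}\zeta$ are linear first integrals
of~\eqref{eq:nve}. They converge, because~\eqref{eq:fuchs} is Fuchsian. We use them as coordinates
$\xi,\eta,\zeta$ on the space of solutions. The solutions with $\xi=\eta=0$ are bounded at infinity, and those with
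$\xi\ne0$ are asymptotic to a multiple of $w\,r$.

By Lemma~\ref{lm:zig}, we may assume that the initial form of $F$ is independent of those of the $Q_l$. It is then
a $G$-invariant polynomial in $\zeta$ and $\eta\xi^l$ that involves $\eta\xi^l$. Hence $G$ preserves the foliation
by the common level curves of $\zeta$ and $\eta\xi^l$.

(c) If $l\ge1$, then the singular set of this foliation is the line $\xi=\eta=0$. This line is $G$-stable, which
contradicts Lemma~\ref{lm:bounded}. This proves {\sf (i)}.

If $l=0$, then the line $\eta=\zeta=0$ is $G$-stable. It is spanned by a solution $z\sim w\,r$ with $\ell z=0$, which
changes sign around none or two of the $e_i$. In the first case, $z_i=r_i(w-e_i)$ for all $i$. Then
$\sum\ell_ir_ie_i=0$ for generic $e$, and so some $r_i$ vanishes. In the second case,
$z=\sqrt{(w-e_j)(w-e_k)}\;r$, and $z_i(e_i)=0$ gives $r_i=0$. This proves {\sf (ii)}.

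(d) Let $p=0$, with no parameter. Take $Q_1=S^2$, $Q_2=H$, and $Q_3=T^2$. Choose generators $\xi,\eta,\zeta$ of the
ideal of $W$ of weights $0,1,2$. The function $q_3$ has weight $2$, and its initial form is a non-degenerate
quadratic form. After changing $\zeta$, we have $q_3=\xi\zeta+\beta(\xi)\eta^2$, and we may assume that $\beta(0)=1$.
The volume form is $\xi^{-1}g(\xi)\,dq_1\,dq_2\,dq_3\,d\eta\,d\xi$ with $g(0)\ne0$. If $p$ is isolated, then
$\vp(\xi)=Y_n\xi$ has order $l+1\ge2$. As above, $f$ is a polynomial in $q_1,q_2,q_3$, and $\eta g\vp/\xi$. So $G$
preserves the foliation with first integrals $\xi\zeta+\eta^2$ and $\eta\xi^l$. It is generated by
\[
    \xi^2\partial_\xi-l\xi\eta\,\partial_\eta+(2l\eta^2-\xi\zeta)\,\partial_\zeta .
\]
Its singular set is again the line $\xi=\eta=0$, a contradiction. The case $p=\infty$ is symmetric.
\end{proof}

\begin{cl}\label{cor:ell}
If $H$ is integrable, then each isolated elliptic point is simple, and its index is a negative real number.
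\end{cl}
\begin{proof}
The index equals $1/(1-\nu^2)$ at $p=0$, and likewise at $p=\infty$. At the other points, it equals
$-1/\bigl(2(n-1)(n-2)\bigr)$.
\end{proof}

\section{Two limit systems}\label{sect:limit}

\noindent
Fix $\tau\in\BC^\times$ and set $\esi=\tau-\tau^{-1}$. In this section, we use the coordinates
\[
   s=S_1,\quad m=S_1+T_1,\quad x=(S_2,S_3),\quad y=(T_2-\tau S_2,\ T_3-\tau S_3).
\]
For a plane vector $g=(g_2,g_3)$, put $g^\perp=(g_3,-g_2)$. Suppose that a Hamiltonian $H$ depends only on
$s,m,y$, and let $g=-\tau\nabla_yH$. Then the equations of motion are
\begin{equation}\label{eq:smxy}
\begin{aligned}
  \dot x&=(H_s+H_m)\,x^\perp-s\,g^\perp, &\qquad \dot s&=\lg x,g^\perp\rg,\\
  \dot y&=H_m\,y^\perp-\tau H_s\,x^\perp+(\esi s+m/\tau)\,g^\perp, & \dot m&=-\lg y,g^\perp\rg/\tau .
\end{aligned}
\end{equation}
Let $\sfb=\diag(\beta_2,\beta_3)$, where $\beta_2\ne\beta_3$.

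\begin{prop}\label{prop:pend}
If $\beta_1\beta_2\beta_3\esi\ne0$, then $H=\frac12\beta_1m^2-\frac1{2\tau}\lg y,\sfb y\rg$ has no polynomial first
integral independent of $S^2,T^2,H$.
\end{prop}
\begin{proof}
Put $n=\esi s+m/\tau$. Substitute $x\mapsto x/\delta$, $y\mapsto\delta y$, and let $\delta\to0$. The limit field is
$X'+\beta_1mX''$, where
\[
  X'=n\,\partial+\esi\lg x,(\sfb y)^\perp\rg\,\partial_n,\qquad \partial=\lg(\sfb y)^\perp,\nabla_y\rg,\qquad
  X''=\lg x^\perp,\nabla_x\rg+\lg y^\perp,\nabla_y\rg .
\]
It has the first integrals $m$, $R=\lg x,x\rg$, and $N=n^2-2\esi\lg x,y\rg$. Suppose that the assertion is false.
Applying Lemma~\ref{lm:zig} twice, we find a polynomial integral $F_0+mF_1+\cdots$ of the limit field such that
$F_0$ is independent of $R$ and $N$. Then
\[
    X'F_0=0,\qquad X'F_1=-\beta_1X''F_0 .
\]

The field $X'$ preserves $x$, $N$, and $I=\lg y,\sfb y\rg$. A generic common level set $E$ of these functions is an
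irreducible curve. Hence $F_0$ is a rational function of $x,N,I$. Now $X''N=0$ and
$X''I=2(\beta_2-\beta_3)y_2y_3$. Therefore $X'F_1=\ap+\ap'y_2y_3$ on $E$, with constants $(\ap,\ap')\ne(0,0)$.

The conic $I=\mathrm{const}$ has a parameter $t$ such that $\partial$ is proportional to $t\partial_t$ and $y_2y_3$
is proportional to $t^2-t^{-2}$. The curve $E$ is then given by $n^2=\Phi:=N+At+Bt^{-1}$. Here $NAB\ne0$ and
$A^2\ne B^2$ for generic levels. Take the part of $F_1|_E$ that is odd in $n$. After rescaling $\ap'$, it yields a
Laurent polynomial $g(t)$ with
\[
    \Phi\,t\partial_tg+\tfrac12\,g\,t\partial_t\Phi=\ap+\ap'(t^2-t^{-2}).
\]
Comparison of degrees shows that $g=g_+t+g_0+g_-t^{-1}$. The coefficients of $t^{\pm1}$ and $t^{\pm2}$ give
\[
   2Ng_+=-Ag_0,\qquad 2Ng_-=-Bg_0,\qquad Ag_+=Bg_- .
\]
Hence $g=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:model}
Let $H=\mu sm-\frac1{2\tau}\lg y,\sfb y\rg+m\,\lb(m,y)$, where $\mu\ne0$ and $\lb$ is a linear form. If $H$ has a
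polynomial first integral independent of $S^2,T^2,H$, then the number
\[
     \omega^2:=\Bigl(1+\frac{3\esi\beta_2}{4\mu}\Bigr)\Bigl(1+\frac{3\esi\beta_3}{4\mu}\Bigr)
\]
is real and $\omega^2\ge\frac14$.
\end{prop}
\begin{proof}
Dividing $H$ by $\mu$, we may assume that $\mu=1$. Substitute
\begin{equation}\label{eq:scale}
    x\mapsto x/\delta,\qquad y\mapsto\delta y,\qquad m\mapsto\delta^2m/\tau .
\end{equation}
The resulting field $X_\delta$ is polynomial in $\delta$, and $X_0$ is
\begin{equation}\label{eq:model}
  \dot x=s\,x^\perp,\quad \dot y=s\,(y+\esi\sfb y)^\perp-m\,x^\perp,\quad
  \dot s=\lg x,(\sfb y)^\perp\rg,\quad \dot m=(\beta_2-\beta_3)y_2y_3 .
\end{equation}
Up to factors, the initial forms of $S^2$, $T^2-\tau^2S^2$, and $H$ are
\begin{equation}\label{eq:RNh}
    R=\lg x,x\rg,\qquad N=2\lg x,y\rg-\esi s^2,\qquad h=sm-\tfrac12\lg y,\sfb y\rg .
\end{equation}
By Lemma~\ref{lm:zig}, $X_0$ has a fourth integral. Suppose that the conclusion fails. Then $\esi\ne0$.

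(a) {\it Linearisation.} On the hypersurface $N=0$, introduce the time $\theta$ by $d\theta=s\,dt$. Put
$\psi=y/\sqrt s$ and $u=\lg x,\psi\rg=\frac12\esi s^{3/2}$. We eliminate $m$ by means of $h$ and use the identity
$\lg\psi,g\rg x^\perp+\lg x,g^\perp\rg\psi=\lg x,\psi\rg g^\perp$ with $g=\sfb\psi$. Then~\eqref{eq:model} becomes
\[
   \frac{dx}{d\theta}=x^\perp,\qquad
   \frac{d\psi}{d\theta}=L\psi-h\,s^{-5/2}x^\perp=L\psi+c\,h\,\bigl(\nabla_\psi u^{-2/3}\bigr)^\perp .
\]
Here $c\ne0$ is a constant, $L\psi=(l_3\psi_3,-l_2\psi_2)$, and $l_i=1+\frac34\esi\beta_i$. Thus $l_2\ne l_3$ and
$l_2l_3=\omega^2$. By symmetry, we may assume that $l_3\ne0$.

Apply Lemma~\ref{lm:zig} along $N=0$ and then along $h=0$. We obtain a rational first integral on $\{N=0\}$ whose
restriction $F_0$ to $\{h=0\}$ is defined and is independent of $R$. Since $X_0$ is invariant under the weighted
scaling of $x,y,m$, we may fix the generic level $R=1$ and take $x=(\cos\theta,-\sin\theta)$. Write
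$\psi=e^{\theta L}\xi$. Then $F_0$ is a non-constant algebraic function of $\xi$.

Let $\gamma$ be a loop in the $\theta$-plane with winding number zero around each zero of $u$. Set
\[
     \Pi_\gamma(\xi)=\oint_\gamma\lg x(\theta),e^{\theta L}\xi\rg^{-2/3}\,d\theta .
\]
Continuation along $\gamma$ takes $\xi$ to $\xi+c\,h\,(\nabla\Pi_\gamma)^\perp+O(h^2)$ and preserves the integral.
Hence $dF_0\wedge d\Pi_\gamma=0$. The periods $\Pi_\gamma$ are homogeneous of degree $-2/3$, so any two of them are
proportional.

(b) {\it A period.} The vectors $\xi_\pm=(l_3,\pm\sqrt{-1}\,\omega)$ are eigenvectors of $L$. Let
$A=l_3-\omega$ and $B=l_3+\omega$; then $AB=l_3(l_3-l_2)\ne0$. Put $t=(A/B)\exp(2\sqrt{-1}\,\theta)$ and
$r=B^2/A^2$. For $\xi=\xi_+$ and $\xi=\xi_-$, the function $u$ is a nonzero multiple of
\[
     t^{(\omega-1)/2}(1+t)\qquad\text{and}\qquad t^{-(\omega+1)/2}(1+rt),
\]
respectively. Let $\gamma$ be the Pochhammer contour around two consecutive zeros $\theta_0,\theta_0+\pi$ of the
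first function. Then $\Pi=\Pi_\gamma$ is holomorphic near $\xi_+$. Recall Cauchy's formula, understood in the sense
of analytic continuation in $\beta$:
\[
   \int_{-\pi}^{\pi}e^{\sqrt{-1}\,\ap\phi}\bigl(1+e^{\sqrt{-1}\,\phi}\bigr)^{-\beta}d\phi
   =\frac{2\pi\,\Gamma(1-\beta)}{\Gamma(1-\ap)\,\Gamma(1+\ap-\beta)} .
\]
It shows that the coefficient of $\sigma^n$ in $\Pi(\xi_++\sigma\xi_-)$ is a nonzero multiple of
\[
   I_n=\frac{1}{\Gamma(1-\ap_n)\Gamma(1-\ap_n')}\sum_{l=0}^n\binom nl(\ap_n)_l\,(\ap'_n)_{n-l}\,r^l .
\]
Here $\ap_n=\frac13(1-(3n+1)\omega)$, $\ap'_n=\frac13(1+(3n+1)\omega)$, and $(\ap)_l=\ap(\ap+1)\cdots(\ap+l-1)$. As
$\omega$ is not a nonzero integer, $I_0\ne0$.

(c) Suppose that $\omega=0$ or $\omega\notin\mathbb Q$. Then a generic trajectory of the linear system for $(x,\psi)$
is Zariski dense in a level set of $R$ and $q=l_2\psi_2^2+l_3\psi_3^2$. So $F_0$ is a function of $q(\xi)$, and $\Pi$
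is a multiple of $q(\xi)^{-1/3}$. This is impossible, because $q(\xi_+)=0$, while $\Pi(\xi_+)$ is finite and nonzero.

(d) It remains to consider rational $\omega$ with $0<\omega<\frac12$. If $\gamma$ is shifted by $\pi$, then the
period becomes a multiple of $\Pi(\xi_++e^{-2\pi\sqrt{-1}\,\omega}\sigma\xi_-)$. By proportionality, $I_n=0$ whenever
$n\omega\notin\BZ$. The equation $I_1=0$ means that $(1-4\omega)r=-(1+4\omega)$. For this $r$, the sum in $I_2$ equals
\[
    \frac{6-204\,\omega^2}{9(1-4\omega)^2},
\]
which is nonzero for rational $\omega$. Hence $\ap'_2=1$, i.e., $\omega=\frac27$ and $r=15$. But then
$\ap_3=-\frac{13}{21}$ and $\ap'_3=\frac{27}{21}$, and the sum in $I_3$ is
\[
   21^{-3}\,(27{\cdot}48{\cdot}69-45{\cdot}13{\cdot}27{\cdot}48-675{\cdot}13{\cdot}8{\cdot}27
   -3375{\cdot}13{\cdot}8{\cdot}29)<0 .
\]
Thus $I_3\ne0$, a contradiction.
\end{proof}

\section{Trigonometric and stationary points}\label{sect:deg}

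\subsection{Trigonometric points}\label{subs:trig}
Suppose that $\mu_1(p)=0$ and $\mu_2(p)\mu_3(p)\ne0$. By~\eqref{eq:cas}, we have $\ka_2=\pm\ka_3$ in $\BP^1$. After
a change of signs, $\ka_2=\ka_3=:\tau$. The equation $B_1(v_2,v_3)=0$ shows that $\tau\ne0,\infty$ and that
$d_1=\tau(b_2-b_3)$, $d'_1=(b_2-b_3)/\tau$. Hence $b_2\ne b_3$. In the notation of Section~\ref{sect:limit}, we have,
modulo the Casimir elements,
\begin{equation}\label{eq:trig}
    H=Q(s,m)-\tfrac1{2\tau}\lg y,\sfb y\rg,\qquad \sfb=\diag(b_2,b_3),
\end{equation}
where $Q$ is a binary quadratic form. By~\eqref{eq:smxy}, the points of $Z$ on the line $\ka_2=\ka_3=\tau$ are the
zeros of the linear form $Q_s=\partial Q/\partial s$.

\begin{prop}\label{prop:trig}
If $H$ is integrable, $Z$ is finite, and $p$ is trigonometric, then $\iota(p)\le0$.
\end{prop}
\begin{proof}
The form $Q_s$ is nonzero, since $Z$ is finite. Normalise $x_2=x_3=1$. At $p$, we have $y=0$, $Q_s=0$, and
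$\mu_2=-\mu_3=Q_m=:\mu\ne0$.

1) Suppose that $m\ne0$ at $p$. Use the chart $m=1$ with coordinates $s,y_2,y_3$. By~\eqref{eq:smxy}, the linear
parts of $f_1$ and $f_2+f_3$ are
\[
    b_2y_2-b_3y_3\qquad\text{and}\qquad 2\mu(y_2-y_3)+(\esi s+1/\tau)(b_2y_2-b_3y_3).
\]
They vanish only for $y=0$, and there $f_2=\tau Q_s$. Hence $p$ is simple and $\iota(p)=0$.

2) Suppose that $m=0$ at $p$. Then $Q=\mu sm+\mathrm{const}{\cdot}m^2$, and we may assume that $\mu=1$. Put
$\ap_i=\esi b_i/2$. In the chart $s=1$ with coordinates $m,y_2,y_3$, we have $\mu_1=b_3y_3-b_2y_2$ and
\begin{align*}
    f_1&=m\mu_1+(b_3-b_2)y_2y_3/\tau,\\
    f_2&=y_2-(1+2\ap_3)y_3+\tau m+\cdots,\\
   -f_3&=y_3-(1+2\ap_2)y_2+\tau m+\cdots .
\end{align*}
The curve $f_2=f_3=0$ is smooth at $p$. To first order, it is parametrised by
\begin{equation}\label{eq:ker}
   \tau m=(\ap_2+\ap_3+2\ap_2\ap_3)\,t,\qquad y_2=(1+\ap_3)\,t,\qquad y_3=(1+\ap_2)\,t .
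\end{equation}
On this curve, $\mu_1=(b_3-b_2)t+\cdots$ and $f_1=(b_3-b_2)Dt^2/\tau+\cdots$, where
\[
    D=1+2(\ap_2+\ap_3)+3\ap_2\ap_3=\tfrac13(4\omega^2-1).
\]
The Poincar\'e residue of $\mu_2\mu_3\,dm\wedge dy_2\wedge dy_3/(f_2f_3)$ on this curve is $-dt/(2\tau)+\cdots$. By
Proposition~\ref{prop:model}, $D\ge0$. If $D>0$, then $\iota(p)=-1/(2D)<0$.

Assume that $D=0$. The fields $X_\delta$ obtained from~\eqref{eq:scale} are graded quadratic. For $X_0$, the displayed
formulae for the $f_i$ are exact, once $\tau m$ is renamed $m$. So $Z(X_0)$ contains the line~\eqref{eq:ker}, and the
points of this line with $t\ne0$ are elliptic. The direction vector $r$ of the line lies in the kernel of $J$. Its
components are $-(1+\ap_2)(1+\ap_3)$, $1+\ap_3$, and $1+\ap_2$. They are nonzero: if $D=0$ and one $\ap_i$ equals
$-1$, then so does the other, which contradicts $b_2\ne b_3$. Condition $(*)$ holds for the
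integrals~\eqref{eq:RNh}, as one sees by differentiating with respect to $m$, then $y$, then $x$.
Lemma~\ref{lm:zig} provides a fourth integral that remains independent at $\delta=0$. By
Proposition~\ref{prop:multiple}{\sf (ii)}, $Z(X_\delta)\simeq Z$ is infinite for small $\delta\ne0$, a contradiction.
\end{proof}

\subsection{Stationary points}
\begin{prop}\label{prop:stat}
If $H$ is integrable, $Z$ is finite, and $p$ is stationary, then $\iota(p)=0$.
\end{prop}
\begin{proof}
After adding Casimir elements, the gradient of $H$ vanishes on $W_p$. Since $b_i\ne0$, the coordinates $\ka_i$ of $p$
lie in $\BC^\times$, and
\[
   H=\tfrac12\textstyle\sum c_i(T_i-\ka_iS_i)^2,\qquad a_i=c_i\ka_i^2,\quad b_i=-c_i\ka_i,\quad c_i\ne0 .
\]
Put $K=\ka_1\ka_2\ka_3$, $n_i=\ka_i+\ka_j\ka_k$, and $\Delta_i=\ka_k^2-\ka_j^2$. Write $\tilde\ka_i=\ka_i+y_i$ for the
variable coordinates, and $\tilde K,\tilde n_i,\tilde\Delta_i$ for the same expressions in the $\tilde\ka_i$.

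Assume that $\iota(p)\ne0$. Then $\mu_1\mu_2\mu_3\ne0$ in the local ring $\mathcal O$ of $Z$ at $p$. As
$0,\infty\in Z$, we have $\dim\mathcal O\le4$. Hence $\mathcal O\simeq\BC[t]/(t^4)$, and each $\mu_i$ generates the
maximal ideal. By Corollary~\ref{cor:ell}, $\det P\ne0$.

1) The linear part of $f$ is the vector product $(cy)\times n$. So the tangent line to $Z$ is spanned by the vector
$x$ with $x_i=n_i/c_i$. Since $d\mu_i(x)=-\Delta_i$, the $\ka_i^2$ are pairwise distinct. The relations
$\sum\mu_i=\sum\mu_i\tilde\ka_i^2=0$ in $\mathcal O$ give $\mu_i=t\tilde\Delta_i$, where $t$ generates the maximal
ideal. By~\eqref{eq:f}, there are $\ap',\gamma'\in\mathcal O$ such that
\[
    a_i+b_i\tilde\ka_i=\ap'+t\tilde\ka_i^2,\qquad b_i+c_i\tilde\ka_i=\gamma'\tilde\ka_i-t\tilde\ka_j\tilde\ka_k .
\]
With $\ap=\ap'-t\tilde K$ and $\gamma=\gamma'+t$, these equations yield
\[
    c_iy_i^2=\ap+\gamma\tilde\ka_i^2,\qquad c_iy_i=\gamma\tilde\ka_i-t\tilde n_i .
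\]
The first one shows that $\ap,\gamma\in(t^2)$. The second one then gives $y\equiv-tx \pmod{t^2}$ and
$t^2\tilde n_i^2=c_i(\ap+\gamma\ka_i^2)$. Hence $\sum\Delta_i\tilde n_i^2/c_i\in(t^2)$, which means that
\begin{equation}\label{eq:E12}
   \textstyle\sum\Delta_in_ix_i=0,\qquad \sum\Delta_i(x_i^2-\ka_ix_jx_k)=0 .
\end{equation}
The general solution of the first equation is $x_i=\xi\,n_i(\ka_i^2-1)+\eta\,\ka_i$. On substituting it, the second
equation becomes $\xi\eta\sum\Delta_i\ka_i^4=0$. The last sum is a nonzero Vandermonde determinant.

If $\xi=0$, then $0=J\ka=P\ka-2P'\ka^\vee=-P\ka$, which is impossible. So $\eta=0$, and we rescale $H$ to make
$\xi=1$. Then $a_i-c_i=1$ whenever $n_i\ne0$. If this held for all $i$, then~\eqref{eq:det} would give
$\det P=-\sum a_id_i=0$. Since $n_i=0$ means that $\ka_i^2=-K$, exactly one $n_i$ vanishes, say $n_1$. Thus
\[
    \ka_1=-\ka_2\ka_3,\qquad a_2-c_2=a_3-c_3=1,\qquad e:=a_1-c_1\ne1 .
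\]
By~\eqref{eq:det}, $\det P=(1-e)a_1d_1$ and $\det P'=(e-1)c_1d'_1$. Since $a_2a_3/a_1=c_2c_3/c_1$, we obtain
\begin{equation}\label{eq:e}
  \iota(0)+\iota(\infty)=\frac{(a_1-a_2)(a_1-a_3)}{(e-1)a_1}-\frac{(c_1-c_2)(c_1-c_3)}{(e-1)c_1}=\frac{e-2}{e-1}.
\end{equation}

2) Let $\gamma=c_2-c_3=a_2-a_3$. Choose complex angles $\phi,\phi'$ such that
\[
  \cos^2\phi'=c_2/\gamma,\quad \sin^2\phi'=-c_3/\gamma,\quad \cos\phi=-\ka_2\cos\phi',\quad \sin\phi=-\ka_3\sin\phi' .
\]
Then $2H=\gamma\,m_+m_-+c_1(T_1-\ka_1S_1)^2$, where
\[
    m_\pm=S_2\cos\phi\pm S_3\sin\phi+T_2\cos\phi'\pm T_3\sin\phi' .
\]
Pass to the new standard basis $(S_2\cos\phi+S_3\sin\phi,\ S_3\cos\phi-S_2\sin\phi,\ S_1)$ of the first ideal, and to
the similar basis of the second ideal with $\phi'$. Use the notation of Section~\ref{sect:limit} for these bases, with
$\tau=\ka_1$. Since $\sin2\phi=-\tau\sin2\phi'$ and $\cos2\phi-\cos2\phi'=2/\gamma$, we have
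\[
   m_+=m,\qquad m_-=2s/\gamma+m\cos2\phi'-y_2\sin2\phi',\qquad T_1-\ka_1S_1=y_3 .
\]
So $H$ is as in Proposition~\ref{prop:model}, with $\mu=1$, $\beta_2=0$, and $\beta_3=-\ka_1c_1$. Here
$\omega^2=1-\frac34e$. Therefore $e$ is real and $e<1$. Then~\eqref{eq:e} is positive, which contradicts
Corollary~\ref{cor:ell}.
\end{proof}

Corollary~\ref{cor:ell} and Propositions~\ref{prop:trig} and \ref{prop:stat} are incompatible with
Proposition~\ref{prop:sum}. This proves the following.

\begin{thm}\label{thm:curve}
If $H$ is integrable, then $Z$ contains a curve.
\end{thm}

\section{Curves of Euler subspaces}\label{sect:curves}

\noindent
Here we prove the implication {\sf (2)}$\Rightarrow${\sf (3)} of Theorem~\ref{thm:main}. Let $H$ be integrable and
let $\Gamma\subset Z$ be an irreducible curve.

Suppose first that $\ell P=\ell P'=0$ for a row vector $\ell\ne0$. Then $\ell_i(d_i-d'_i)=0$ for all $i$, and at least
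two of the $\ell_i$ are nonzero. Hence $d=d'$, and $H$ is of type {\sf (M)} by~\eqref{eq:det}. From now on, we assume
that there is no such $\ell$.

\subsection{Curves with a constant coordinate}
Suppose that $\ka_2$ and $\ka_3$ are constant on $\Gamma$. Then $B_1(v_2,v_3)=0$. Since $b_1\ne0$, we have
$B_2(v_3,\cdot)\ne0$, so a generic point of $\Gamma$ is trigonometric. Hence $H$ is equivalent to~\eqref{eq:trig} with
$Q_s=0$, i.e., $Q=\frac12b_1m^2$. Proposition~\ref{prop:pend} shows that $\tau=\pm1$. Then
$a=c=(b_1,-\tau b_2,-\tau b_3)$, which is of type {\sf (M)}.

Suppose that only $\ka_1=\tau$ is constant. Interchanging $S$ and $T$ if necessary, we may assume that
$\tau\ne\infty$. Then the $f_i(\tau,\ka_2,\ka_3)$ are multiples of one irreducible polynomial involving both variables.
Their coefficients with respect to $1,\ka_2,\ka_3,\ka_2\ka_3$ are the rows of
\[
  \begin{pmatrix}
    \tau d_1 & -b_3-\tau b_2 & b_2+\tau b_3 & -d'_1\\
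    \tau b_3 & d_2+\tau b_1 & -b_1-\tau d'_2 & -b_3\\
    -\tau b_2 & b_1-\tau d'_3 & d_3-\tau b_1 & b_2
  \end{pmatrix}.
\]
So $d'_1f_2=b_3f_1$ and $d'_1f_3=-b_2f_1$. Using $\sum d_i=\sum d'_i=0$, we get
\[
   \tau d_1=\tau d'_1,\qquad d_1d'_1=b_2^2+b_3^2+2\tau b_2b_3,\qquad \tau d_1'^{\,2}=\tau(b_2^2+b_3^2)+2b_2b_3 .
\]
It follows that $\tau d_1d'_1=(b_3+\tau b_2)(b_2+\tau b_3)$. Then $f_1$ is reducible, a contradiction.

Thus we may assume that no $\ka_i$ is constant on $\Gamma$. We regard $\Gamma$ as a curve in $\BC^3$.

\begin{lm}\label{lm:line}
After interchanging $S$ and $T$ if necessary, $\Gamma$ is a straight line.
\end{lm}
\begin{proof}
1) We show that $\Gamma$ may be assumed to lie in a two-dimensional subspace $\Pi\subset\BC^3$. If $\ell P'=0$ with
$\ell\ne0$, then $\ell P\ka=0$ on $\Gamma$ by~\eqref{eq:PP}, and $\ell P\ne0$. The case $\det P=0$ is symmetric.

Let $P$ and $P'$ be invertible, and put $N=(P')^{-1}P$. The quadratic forms $q_i=\ka_i(N\ka)_i$ agree on $\Gamma$. If
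$\Gamma$ spans $\BC^3$, then its image in $\BP^2$ is a conic, and $\sum\lb_iq_i=0$ for some $\lb\ne0$ with
$\sum\lb_i=0$. The matrix $\diag(\lb)N$ is then skew-symmetric, hence singular. So we may assume that $\lb_1=0$ and
$\lb_2=-\lb_3\ne0$. Then $(N\ka)_2=N_{23}\ka_3$. Therefore $\ka_1=N_{23}$ on $\Gamma$, a contradiction.

2) Suppose that $\Gamma\subset\Pi$ is not a line through the origin. Then $P\ka$ and $P'\ka^\vee$ are linearly
dependent for all $\ka\in\Pi$. If $P$ is injective on $\Pi$, then $P'\ka^\vee=h(\ka)P\ka$ for a linear form $h$, and
$\Gamma$ is the line $h=1$.

Otherwise, $P\ka$ and $P'\ka^\vee$ lie in a fixed line for all $\ka\in\Pi$, so the $f_i|_\Pi$ are proportional. Since
$P'$ has rank at least $2$, the products $\ka_j\ka_k$ are linearly dependent on $\Pi$. Hence two of the $\ka_i$ are
proportional on $\Pi$, say $\ka_2=\tau\ka_3$ with $\tau\ne0$. The coefficients of the $f_i|_\Pi$ with respect to
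$\ka_1,\ka_3,\ka_1\ka_3,\ka_3^2$ are the rows of
\[
  \begin{pmatrix}
    d_1 & b_2-\tau b_3 & b_3-\tau b_2 & -\tau d'_1\\
    b_3 & \tau d_2-b_1 & \tau b_1-d'_2 & -\tau b_3\\
    -b_2 & d_3+\tau b_1 & -b_1-\tau d'_3 & \tau b_2
  \end{pmatrix}.
\]
Proportionality gives $d_1=d'_1$ and
\[
   d_1(d_2+d'_3)=2b_2b_3/\tau-b_2^2-b_3^2,\qquad d_1(d_3+d'_2)=2\tau b_2b_3-b_2^2-b_3^2 .
\]
Adding these, we get $\tau d_1^2=-(b_2-\tau b_3)(b_3-\tau b_2)$. Thus $f_1|_\Pi$ is the product of a linear form and a
polynomial in $\ka_3$. This contradicts the assumptions on $\Gamma$.
\end{proof}

\subsection{Lines through the origin}
Let $\Gamma=\BC\ka$ with $\ka_1\ka_2\ka_3=1$. Then $P\ka=P'\ka^\vee=0$, that is,
\[
    d_i=b_k\ka_k\ka_j^2-b_j\ka_j\ka_k^2,\qquad d'_i=\ka_i^2(b_k\ka_k-b_j\ka_j).
\]
If the $\ka_i^2$ are all equal, then we may assume that $\ka=(1,1,1)$. In this case $a=b=c$ modulo the Casimir
elements, which is of type {\sf (M)}. Otherwise, the relation $\sum d'_i=0$ shows that $b_i\ka_i=u+v\ka_i^2$ for some
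$u,v$. Hence $d_i=u(\ka_j^2-\ka_k^2)$ and $d'_i=v(\ka_j^{-2}-\ka_k^{-2})$. This is {\sf (S)}.

\subsection{Other lines}
Let $\ka_i=v_i+u_iy$ on $\Gamma$, where all $u_i\ne0$ and $0\notin\Gamma$. By~\eqref{eq:f}, $\mu_i$ is a polynomial of
degree one in $y$, with leading coefficient
\begin{equation}\label{eq:lead}
     b_ku_k-b_ju_j=d'_iu_ju_k/u_i\ne0 .
\end{equation}
The $\ka_i^2$ are not all identically equal. Hence $\mu_i=t\,(\ka_k^2-\ka_j^2)$ for a rational function $t(y)$. At the
point where $\ka_i=0$, the equation $f_j=0$ reads $\ka_j\mu_j=b_i\ka_k$. If $\ka_k\ne0$ there, then
\begin{equation}\label{eq:b}
     b_i=-(t\,\ka_j\ka_k)\big|_{\ka_i=0}.
\end{equation}

Suppose that the differences $\ka_k^2-\ka_j^2$ have no common zero. Then $t$ is a polynomial, so these differences have
degree at most one. After changing signs and rescaling $y$, we have $\ka_i=v_i+y$ with distinct $v_i$, and $t$ is a
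nonzero constant. Let $g(v)=\prod(v-v_i)$. Then~\eqref{eq:b} gives $b_i=-t\,g'(v_i)$, while~\eqref{eq:lead} gives
$b_k-b_j=2t(v_k-v_j)$. So the quadratic polynomial $g'(v)+2v$ takes the same value at three points, which is absurd.

Thus we may assume that the $\ka_i^2$ agree at $y=0$. After changing signs, $\ka_i=v+u_iy$ with $v\ne0$ and distinct
$u_i$. Now $\mu_i=ty\,(u_k-u_j)(\ka_j+\ka_k)$. The three sums $\ka_j+\ka_k$ have no common zero and are not all constant.
Hence $ty$ is a nonzero constant, and we rescale $y$ to make $ty=1$. Let $g(u)=\prod(u-u_i)$. Then~\eqref{eq:lead}
and~\eqref{eq:b} give
\[
    b_ku_k-b_ju_j=u_k^2-u_j^2,\qquad b_iu_i=v\,g'(u_i).
\]
So the polynomial $v\,g'(u)-u^2$ is constant, i.e., $v=\frac13$ and $\sum u_i=0$. Evaluating $\mu_i$ at $y=0$ and
using~\eqref{eq:lead} once more, we find that
\[
   3d_i=2(u_k-u_j)-(b_k-b_j),\qquad d'_i=u_1u_2u_3\,(u_j^{-2}-u_k^{-2}).
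\]
This is {\sf (A)}. The implication {\sf (2)}$\Rightarrow${\sf (3)} is proved.

\section{The three families and compatible brackets}\label{sect:three}

\noindent
The implication {\sf (3)}$\Rightarrow${\sf (2)} is known. We check it in our normalisation. Two
Hamiltonians~\eqref{eq:H}, with coefficients $(a,b,c)$ and $(\tilde a,\tilde b,\tilde c)$, Poisson-commute if
$d$ and $\tilde d$ are linearly dependent, $d'$ and $\tilde d'$ are linearly dependent, and
\[
    d_i\tilde b_i-\tilde d_ib_i=d'_i\tilde b_i-\tilde d'_ib_i=b_k\tilde b_j-b_j\tilde b_k\qquad\text{for all } i .
\]

{\sf (M)} \ Here $P=P'$ and $\det P=0$. If $P\tilde b=0$ and $\tilde b\ne0$, then $F=\sum\tilde b_iS_iT_i$ is a first
integral. The initial forms of $S^2,H,T^2,F$ along $T=0$ are independent. In the matrix realisation of $\so_4$, the
generic members of this family are the Manakov tops. They are produced by the pencil spanned by $[x,y]$ and
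$xAy-yAx$, see~\cite{bols} and \cite[Sect.\,9]{py}.

{\sf (S)} \ For fixed $\ka$, the Hamiltonians with $(u,v)=(1,0)$ and $(u,v)=(0,1)$ commute. Independence is checked
along $T=0$ as above. For a pencil of Lie brackets behind systems of Steklov type, see~\cite{bf}.

{\sf (A)} \ Put $v_i=u_i^2-\frac13(u_1^2+u_2^2+u_3^2)$. Then
\[
   -12\,H=\sum_i\Bigl(3\,\frac{v_j-v_k}{u_j-u_k}\,(S_i+T_i)^2+\frac{v_i}{u_i}\,(S_i-3T_i)^2\Bigr).
\]
Regard $u$ and $v$ as elements of a Cartan subalgebra of $\mathsf G_2$, so that the values of the roots at $u$ are
$\pm u_i$ and $\pm(u_j-u_k)$. The fixed-point subalgebra of the Chevalley involution of $\mathsf G_2$ is $\so_4$. Its
elements $e_\ap-e_{-\ap}$ are proportional to $S_i+T_i$ for the long roots and to $S_i-3T_i$ for the short ones. Thus,
up to a factor, $H$ is the restriction to $\so_4$ of the quadratic Hamiltonian with coefficients $\ap(v)/\ap(u)$ from
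the Mishchenko--Fomenko subalgebra of $u$. This is the \PC\ subalgebra produced by Vinberg's quasi-derivation $D_u$,
see~\cite[Sect.\,2]{py}. For generic $u$, the restricted system has a fourth polynomial integral~\cite{mf,rs}.

This extends to all $u$. Indeed, the dimension of the space of integrals of degree at most $n$ is upper
semi-continuous in $u$, so it always grows at least as $n^4$. For a subalgebra of $\gS(\so_4)$ of transcendence degree
$3$, the growth is $O(n^3)$. This completes the proof of Theorem~\ref{thm:main}.

\begin{rmk}
The homogeneous components of a first integral that is analytic near the origin are again first integrals. Hence a
non-degenerate Hamiltonian outside the three families has no additional analytic integral near the origin, on the
complex Lie algebra or on any real form on which it is real.
\end{rmk}

\end{document}
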